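\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\cc}{\mathbb C}
\newcommand{\zz}{\mathbb Z}
\newcommand{\pp}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Z}{\mathsf Z}
\newcommand{\PT}{\mathrm{PT}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\vir}{\mathrm{vir}}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Bl}{Bl}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\wt}{wt}

\title{Descendents in the Pardon algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that every descendent stable pairs invariant of a projective threefold is the value of a class in Pardon's algebra of $1$-cycles. The same class computes the Gromov--Witten invariant that Pandharipande and Pixton assign to it. The class lives on Kleiman's families of iterated point blow-ups. It follows that the descendent Gromov--Witten/Pairs conjecture for all families of threefolds is equivalent to the MNOP conjecture for families with no insertions at all.
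\end{abstract}

\tableofcontents

\section*{Introduction}

Pardon \cite{pardon} proved the MNOP conjecture \cite{mnop} for primary insertions, on threefolds and families of threefolds with nef anticanonical class. He conjectured that it holds for all families. His method applies to insertions coming from the space of $1$-cycles. He asks in \cite[\S1.4]{pardon} how descendents fit into it.

In the theory of $0$-cycles, Behrend \cite{behrend} turns a moving cycle into a section by passing to the universal family, and then degenerates along the section. We do this to the points at which descendents are inserted. The outcome is that the Pardon algebra of $1$-cycles already contains all descendents, once rational functions of $q$ are allowed as coefficients.

\paragraph{Summary of main result.}
Let $X\to B$ be a smooth projective family of threefolds. Kleiman's iteration \cite{kleiman} is the tower
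$$X_0=B,\qquad X_1=X,\qquad X_{N+1}=\Bl_\Delta(X_N\times_{X_{N-1}}X_N).$$
The fibres of $X_{N+1}\to X_N$ are the fibres of $X\to B$, blown up $N$ times at points. Write $p_N:X_N\to B$ for the projection, and $\ell_i$ for the class of a line in the $i$-th exceptional divisor.

Put $y=(-q)^{1/2}=e^{iu/2}$ and $K=\cc(y)$. For a descendent insertion $S$, let $\Z_\PT(X|S)_\beta$ and $\Z_\GW(X|S)_\beta$ be the two sides of the descendent correspondence of Pandharipande and Pixton \cite{pp1}. The first is a series in $y$ and the second a series in $u$.

We prove (Theorem~\ref{main}) that there are finitely many classes $\Theta_{N,\mathbf m}\in H^*(X_N)\otimes K$ such that
$$\Z(X|S)_\beta=\sum_{N,\mathbf m}p_{N*}\Big(\Theta_{N,\mathbf m}\cdot\Z(X_{N+1}/X_N)_{\beta-m_1\ell_1-\dots-m_N\ell_N}\Big).$$
The invariants on the right have no insertions. The classes $\Theta_{N,\mathbf m}$ do not depend on $\beta$, and \emph{they are the same for the two theories}.

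There is also a converse formula. Together they give Theorem~\ref{equiv}: a threefold satisfies the descendent correspondence if and only if its Kleiman families satisfy the MNOP correspondence without insertions. In particular, Pardon's conjecture implies all of the following:
\begin{itemize}
\item the Pandharipande--Pixton conjecture for every projective threefold, with arbitrary even and odd classes;
\item the rationality of all descendent series of stable pairs;
\item the equivariant version, and the families versions in Conjectures I and II of \cite{pand}.
\end{itemize}

The formula and the equivalence are unconditional. We do not prove the descendent conjecture itself. The Kleiman families contain curves of negative Chern number, so Pardon's theorem does not cover them in general. Section~\ref{uncond} records what follows from known cases.

\paragraph{Outline.}
Section~1 fixes notation and states the two main results that we use, the toric correspondence and the degeneration formula. Section~2 studies the vector that a local insertion defines in the cohomology of the Hilbert schemes of $\pp^2$. We construct a basis of such vectors, in which the coordinates are rational in $y$ and agree in the two theories. Section~3 uses this to trade a descendent at a moving point for lower descendents on the blow-up, and iterates.

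The descendent correspondence was proved for toric threefolds in \cite{pp1}. It was proved for Fano and Calabi--Yau complete intersections in \cite{pp2} and \cite{ob}, by degenerating the threefold. Maulik and Ranganathan \cite{mr} have begun a logarithmic approach.

Several of our ingredients come from earlier work. Triangular systems between descendent and relative invariants are due to Maulik and Pandharipande \cite{mp}. Hu, Li and Ruan \cite{hlr} used them for blow-ups, and Pandharipande and Pixton \cite{pp0} used them for stable pairs. Gathmann \cite{gath} expressed tangency conditions through blow-ups, and Ke \cite{ke} proved blow-up formulas for stable pairs. What we add is the use of moving centres, which reaches all cohomology classes and removes every insertion, and the proof that the coefficients agree in the two theories.

\paragraph{Conventions.}
We work over $\cc$, and cohomology has complex coefficients. Degrees are complex degrees. A {\bf family} is a smooth projective morphism $\pi:X\to B$ with connected fibres of dimension $3$, where $B$ is smooth and quasi-projective. Pullbacks of cohomology classes are often not written.

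Curves lie in fibres, and their classes are taken in $H_2(X,\zz)$. On a family obtained from $X$ by base changes and blow-ups along sections, we record a curve class by two data: its image in $H_2(X,\zz)$, and its degrees on the total transforms of the exceptional divisors. Invariants are summed over the finitely many effective classes with a given record. Thus $\beta-m\ell$ has degree $m$ on the exceptional divisor.

\section{Families of threefolds}

\subsection{Descendent series}

An {\bf insertion} is a formal product $S=\tau_{k_1}(\gamma_1)\cdots\tau_{k_n}(\gamma_n)$, with $k_i\ge0$ and $\gamma_i\in H^*(X)$. Its {\bf order} and {\bf degree} are
$$\|S\|=\sum_i k_i,\qquad \deg S=\sum_i(k_i-1+\deg\gamma_i).$$
It is {\bf primary} if its order is $0$. Put $d_\beta=\int_\beta c_1(T_{X/B})$.

On the moduli space $P_\chi(X/B,\beta)$ of stable pairs, $\tau_k(\gamma)$ is the integral of $\gamma\cdot\ch_{k+2}(\mathbb F)$ along the threefold, where $\mathbb F$ is the universal sheaf. Let $\epsilon$ denote the map from any moduli space to $B$. Define
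$$\Z_\PT(X|S)_\beta=y^{-d_\beta}\sum_\chi q^\chi\,\epsilon_*\big(S\cap[P_\chi(X/B,\beta)]^\vir\big)\in H^*(B)((y)),$$
where $q=-y^2$. This series is homogeneous of degree $\deg S-d_\beta$.

On the Gromov--Witten side we use stable maps with possibly disconnected domain and no contracted connected component. We insert the Pandharipande--Pixton transform of $S$, which is defined in \cite[\S0.5]{pp1} and, for families, in \cite[\S3]{pand}:
\begin{equation}\label{bar}
\overline S=\sum_{P}\pm\prod_{I\in P}\ \sum_{\hat\alpha}\tau_{\hat\alpha}\Big(\widetilde{\mathsf K}_{\alpha_I,\hat\alpha}\cdot\prod_{i\in I}\gamma_i\Big).
\end{equation}
Here $P$ runs over set partitions of $\{1,\dots,n\}$, the sign is the Koszul sign, and $\alpha_I=(k_i+1)_{i\in I}$. The sum over nonempty partitions $\hat\alpha$ is finite. The entries of the universal matrix $\widetilde{\mathsf K}$ are Laurent series in $u$, with coefficients polynomial in the Chern classes of $T_{X/B}$. The symbol $\tau_{\hat\alpha}(\gamma)$ means that we take one marking for each part of $\hat\alpha$, with $\psi_r^{\hat\alpha_r-1}$ at the $r$-th marking, and impose the pushforward of $\gamma$ along the small diagonal. Define
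$$\Z_\GW(X|S)_\beta=(-iu)^{d_\beta}\sum_g u^{2g-2}\,\epsilon_*\big(\overline S\cap[\overline M{}'_g(X/B,\beta)]^\vir\big)\in H^*(B)((u)).$$
The transform is thus part of the notation $\Z_\GW$. It fixes primary insertions.

We write $\Z$ in statements that hold for each of the two theories. We omit $S$ when $S=1$, and write $X/B$ when the base needs to be named. The series $\Z(X|S)_\beta$ is $H^*(B)$-multilinear in the $\gamma_i$ and commutes with base change. For $\beta=0$ it equals $1$ if $S=1$, and $0$ otherwise.

\begin{defn}
The field $K$ embeds in $\cc((y))$ by expansion at $y=0$, and in $\cc((u))$ by $y=e^{iu/2}$. The {\bf correspondence holds} for $(X,S,\beta)$ if $\Z_\PT(X|S)_\beta$ and $\Z_\GW(X|S)_\beta$ are the two expansions of one element of $H^*(B)\otimes K$.
\end{defn}

This includes the rationality of the stable pairs series.

\begin{thm}[Pandharipande--Pixton {\cite[\S0.5]{pp1}}]\label{toric}
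The correspondence holds, torus-equivariantly, for all insertions and all curve classes on a smooth projective toric threefold.
\end{thm}

\subsection{Moving points}

For a section $\sigma$ of a family, we abbreviate $\tau_k([\sigma])$ to $\tau_k(\sigma)$. Every descendent takes this form after a base change.

\begin{lem}\label{move}
Regard $X\times_BX$ as a family over its first factor, with the diagonal section $\Delta$. Pull $S$ back from the second factor. Then
$$\Z(X|\tau_k(\gamma)S)_\beta=\pi_*\Big(\gamma\cdot\Z\big(X\times_BX\,\big|\,\tau_k(\Delta)S\big)_\beta\Big).$$
\end{lem}
\begin{proof}
Move $\gamma$ into the first insertion, which becomes $\tau_k(\mathrm{pr}_1^*\gamma\cdot[\Delta])$. The moduli spaces and their virtual classes are pulled back from $B$. So are all other classes that occur, including those in (\ref{bar}). By the projection formula, $\pi_*$ replaces $\mathrm{pr}_1^*\gamma\cdot[\Delta]$ by its pushforward along $\mathrm{pr}_2$, which is $\gamma$.
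\end{proof}

\subsection{Degeneration}

We only degenerate along bundles of planes $E=\pp(V)$, the spaces of lines in vector bundles $V$ of rank $3$ on $B$. Let $A=H^*(B\GL_3)=\cc[c_1,c_2,c_3]$, which acts on $H^*(B)$ through $V$. The boundary conditions for curves of degree $m$ along $E$ are described by the $A$-modules
$$F_m^\PT=H^*_{\GL_3}(\Hilb^m\pp^2),\qquad F_m^\GW=\bigoplus_{\mu\vdash m}H^*_{\GL_3}\big((\pp^2)^{\ell(\mu)}\big)^{\operatorname{Aut}\mu}.$$
Both are free. By G\"ottsche's formula (\ref{goe}) below they have the same rank, namely the number of partitions of $m$ with parts in three colours.

Let $W$ be a family containing $E$ as a divisor. By the Leray--Hirsch theorem, its relative invariants of degree $m$ along $E$ form a Laurent series $\Z(W/E|S)_\beta$ with coefficients in $H^*(B)\otimes_AF_m$. We normalize by the same powers of $y$ and $-iu$ as before. In the Gromov--Witten case, $\overline S$ is now formed with the logarithmic tangent bundle and the relative diagonals \cite[\S1]{pp2}.

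Suppose $W$ has a double point degeneration to $W_1\cup_EW_2$, and the classes in $S$ extend to the total space of the degeneration. The degeneration formula reads
\begin{equation}\label{deg}
\Z(W|S)_\beta=\sum\pm\big\langle\Z(W_1/E|S_1)_{\beta_1},\ \Z(W_2/E|S_2)_{\beta_2}\big\rangle .
\end{equation}
The sum is over all splittings of $\beta$ and all ways of distributing the factors of $S$. For stable pairs, the bracket is $(-1)^m$ times the Poincar\'e pairing. For stable maps, it is the Poincar\'e pairing on each summand, multiplied by a nonzero constant and a power of $u$.

Formula (\ref{deg}) is due to Li \cite{li} for stable maps. For stable pairs it is due to Li--Wu \cite{liwu}; see also \cite{mpt}. It is an identity of virtual cycles constructed relative to the base, and we use it over $B$ and equivariantly.

Its compatibility with (\ref{bar}) is in \cite[\S1]{pp2} and \cite[\S5]{ob}. The reason does not involve $B$. The markings lie in the smooth locus of the expanded target, and (\ref{bar}) is formed from the tangent bundle and the diagonals of this locus. Markings on different sides of $E$ never meet, so only those set partitions contribute that are compatible with the distribution of the markings.

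\section{States at a point}

\subsection{Two caps}

Let $V$ be the standard representation of $\GL_3$. Let $Y^+=\pp(V\oplus\cc)$, with origin $o$ and plane at infinity $E_\infty$. Let $Y^-=\Bl_oY^+$, with exceptional divisor $E_0$. Then $Y^-$ is a $\pp^1$-bundle over $\pp(V)$ with sections $E_0$ and $E_\infty$. Both $Y^+$ and $Y^-$ are toric for the maximal torus of $\GL_3$.

Write $(m,j)$ for the curve class on $Y^-$ of degree $m$ on $E_\infty$ and $j$ on $E_0$. It is effective only if $j\le m$. The class $(j,j)$ is $j$ times the fibre class.

Let $h=c_1(\OO_{\pp(V)}(1))$, and let $\varepsilon_a$ be the pushforward of $h^a$ from $E_0$. Note that $\deg\tau_k(\varepsilon_a)=k+a$ and $\deg\tau_k(o)=k+2$.

Other insertions on a threefold can move into a cap, and we keep track of them as follows. Fix integers $k_1,\dots,k_n\ge0$. Put
$$R=\cc[s_1,\dots,s_n]/(s_1^2,\dots,s_n^2),\qquad U=\prod_{i=1}^n\big(1+s_i\tau_{k_i}(1)\big).$$
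Give $s_i$ degree $1-k_i$, so that $U$ has degree $0$. Our ring of coefficients is
$$\Omega=A\otimes K\otimes R.$$
It embeds in $\Omega_\PT=(A\otimes R)((y))$ and in $\Omega_\GW=(A\otimes R)((u))$. From now on we extend the scalars of $F_m$ to $\Omega_\PT$ or $\Omega_\GW$.

\begin{defn}
Let $\alpha$ be a monomial in the $\tau_k(o)$, let $\lambda$ be a monomial in the $\tau_k(\varepsilon_a)$, and let $j\in\zz$. In each theory, define elements of $\prod_{m\ge0}F_m$ by
$$v^+(\alpha)=\sum_m\Z(Y^+/E_\infty|\alpha U)_m,\qquad v^-_j(\lambda)=\sum_m\Z(Y^-/E_\infty|\lambda U)_{(m,j)}.$$
We call these elements {\bf states}. Their {\bf weights} are
$$\wt v^+(\alpha)=\deg\alpha,\qquad \wt v^-_j(\lambda)=\deg\lambda+2j.$$
\end{defn}

Now let $X\to B$ be a family with a section $\sigma$, and let $\tilde X=\Bl_\sigma X$, with exceptional divisor $E$. We read $\alpha$ as an insertion on $X$, with $\sigma$ in place of $o$. We read $\lambda$ as an insertion on $\tilde X$, with $E$ in place of $E_0$.

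Given homogeneous classes $\gamma_1,\dots,\gamma_n\in H^*(X)$, choose variables $x_i$ of the same parities, with $x_i^2=0$. Put
$$\mathbf U=\prod_i\big(1+x_i\tau_{k_i}(\gamma_i)\big).$$
We specialize $\Omega$ by
\begin{equation}\label{spec}
c_r\longmapsto c_r(\sigma^*T_{X/B}),\qquad s_i\longmapsto x_i\,\sigma^*\gamma_i .
\end{equation}

\begin{lem}\label{glue}
Let $\nu$ be an insertion on $X$ whose classes restrict to zero on $\sigma$. In each theory and for each $\beta$ there is a linear form $f$ on $\prod_mF_m$, linear over the specialization (\ref{spec}), such that
$$f\big(v^+(\alpha)\big)=\Z(X|\alpha\,\nu\,\mathbf U)_\beta,\qquad f\big(v^-_j(\lambda)\big)=\Z(\tilde X|\lambda\,\nu\,\mathbf U)_{\beta-j\ell}$$
for all $\alpha$, $j$ and $\lambda$. Its $m$-th component is the pairing with $\Z(\tilde X/E|\nu\,\mathbf U)_{\beta-m\ell}$, and vanishes for $m\gg0$.
\end{lem}
\begin{proof}
Blowing up $\sigma\times0$ in $X\times\mathbb A^1$ degenerates $X$ to $\tilde X\cup_EY^+$. Here $Y^+$ is twisted by $\sigma^*T_{X/B}$. Blowing up further the strict transform $\Sigma$ of $\sigma\times\mathbb A^1$ degenerates $\tilde X$ to $\tilde X\cup_EY^-$.

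Extend the classes in $\mathbf U$ and $\nu$ by pullback from $X$. On either cap, such a class $\gamma$ restricts to the class $\sigma^*\gamma$ from the base. Hence $\mathbf U$ restricts to the specialization of $U$, and no factor of $\nu$ contributes on the cap.

Extend $[\sigma]$ by $[\Sigma]$, and extend $\varepsilon_a$ along the exceptional divisor over $\Sigma$. These extensions vanish on the component $\tilde X$, so $\alpha$ and $\lambda$ contribute only on the cap.

Now apply (\ref{deg}) to both degenerations. The factor coming from $\tilde X/E$ is the same in both. Finally, $\beta-m\ell$ is not effective for large $m$, because $rL-E$ is relatively ample for $L$ relatively ample on $X$ and $r\gg0$.
\end{proof}

\subsection{Tautological classes}

Let $\mathcal D\subset\Hilb^j\pp^2\times\pp^2$ be the universal subscheme. Put
$$g_{k,a}=\int_{\pp^2}\ch_{k+2}(\OO_{\mathcal D})\,h^a\ \in H^*(\Hilb^j\pp^2),\qquad k\ge0,\quad 0\le a\le2 .$$
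This class has degree $k+a$. We need two facts.

First, Ellingsrud and Str{\o}mme \cite{es} proved that $H^*(\Hilb^j\pp^2)$ is generated by the Chern classes of tautological bundles. By Riemann--Roch, it is therefore generated by the $g_{k,a}$ of positive degree.

Second, the Poincar\'e polynomials $P_j(t)$ of these Hilbert schemes satisfy \cite{goe}
\begin{equation}\label{goe}
\sum_{j\ge0}P_j(t)z^j=\prod_{m\ge1}\prod_{a=0}^2\frac1{1-t^{m-1+a}z^m}.
\end{equation}

\begin{lem}\label{stable}
Fix $w$. For $j\gg0$, the $g_{k,a}$ of positive degree satisfy no polynomial relation of degree at most $w$.
\end{lem}
\begin{proof}
By (\ref{goe}), the coefficients of $P_j(t)$ stabilize to those of $\prod_{k+a>0}(1-t^{k+a})^{-1}$. This is the Hilbert series of the polynomial ring on these generators, and that ring surjects onto the cohomology.
\end{proof}

The next lemma is standard; compare \cite[\S2]{pp0}.

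\begin{lem}\label{lowest}
Let $Y$ be $Y^-$ or $\pp^1\times\pp^2$, viewed as a $\pp^1$-bundle over $\pp^2$. Consider stable pairs in $j$ times the fibre class, either on $Y$ or relative to one section. Then $\chi\ge j$. For $\chi=j$, the moduli space is $\Hilb^j\pp^2$ with its fundamental class, and the relative evaluation map is the identity. If $\iota$ is the inclusion of a section other than the relative one, then $\tau_k(\iota_*h^a)$ restricts to $g_{k,a}$.
\end{lem}
\begin{proof}
The pair lies over a finite subscheme of $\pp^2$, and we can trivialize the bundle near it. The sheaf then pushes forward to a vector bundle of rank $j$ on $\pp^1$, which is generically generated by global sections. So $\chi\ge j$. Equality holds exactly when this bundle is trivial, that is, when the pair is pulled back from a subscheme of length $j$. A stable expansion of the target increases $\chi$.

Thus the moduli space for $\chi=j$ is $\Hilb^j\pp^2$. It is smooth of the expected dimension $2j$, and the universal sheaf is the pullback of $\OO_{\mathcal D}$.
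\end{proof}

\begin{defn}
For each $j\ge0$ choose a set $\mathcal B_j$ of monomials in the $\tau_k(\varepsilon_a)$ with $k+a>0$, such that the corresponding monomials in the $g_{k,a}$ form a basis of $H^*(\Hilb^j\pp^2)$. We take
$$\mathcal B_0=\{1\},\qquad\mathcal B_1=\{1,\ \tau_0(\varepsilon_1),\ \tau_0(\varepsilon_2)\}.$$
The {\bf tautological states} are $e_{j,\lambda}=v^-_j(\lambda)$, for $j\ge0$ and $\lambda\in\mathcal B_j$.
\end{defn}

\subsection{Comparison of the two theories}

The next proposition is the central step. It does not use an identification of $F^\PT_m$ with $F^\GW_m$, or any relative correspondence.

\begin{prop}\label{key}
Let $v$ be one of the states $v^+(\alpha)$ or $v^-_{j'}(\lambda')$. There are elements $c^{j,\lambda}\in\Omega$, all but finitely many of them zero, such that
$$v=\sum_{j\ge0}\ \sum_{\lambda\in\mathcal B_j}c^{j,\lambda}\,e_{j,\lambda}$$
holds in both theories. The coefficient $c^{j,\lambda}$ is homogeneous of degree $\wt v-2j-\deg\lambda$. If $v=v^+(\alpha)$ with $\alpha\ne1$, then $c^{0,1}=0$.
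\end{prop}
\begin{proof}
Fix $M\ge0$, and work first in $F_{\le M}=\bigoplus_{m\le M}F_m$.

\emph{Step 1. Test forms.}
Let $d\le M$ and $\nu\in\mathcal B_d$. Read $\nu$ as an insertion on $Y^+$, by pushing forward the classes $h^a$ from $E_\infty$. Apply Lemma~\ref{glue} equivariantly, with $X=Y^+$, $\sigma=o$, all $\gamma_i=1$, and curves of degree $d$. We obtain a linear form $f_{d,\nu}$. It involves only the components with $m\le d$, and
\begin{equation}\label{test}
f_{d,\nu}\big(v^+(\alpha)\big)=\Z(Y^+|\alpha\nu U)_d,\qquad f_{d,\nu}\big(v^-_j(\lambda)\big)=\Z(Y^-|\lambda\nu U)_{(d,j)}.
\end{equation}
These are absolute equivariant invariants of projective toric threefolds. By Theorem~\ref{toric}, each of them is an element of $\Omega$, and it is the same element in the two theories. By the dimension formula for stable pairs, $f_{d,\nu}(v)$ is homogeneous of degree
\begin{equation}\label{homog}
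(\deg\nu-4d)+\wt v .
\end{equation}

\emph{Step 2. The Gram matrix.}
Let $G=\big(f_{d,\nu}(e_{j,\lambda})\big)$, with $d,j\le M$. By Step 1 it is one square matrix over $\Omega$, common to both theories. Choose a basis of $F_{\le M}$ in each theory. Then $G=\mathcal F\mathcal E$, where $\mathcal F$ is the matrix of the forms and $\mathcal E$ is the matrix of the tautological states. These two matrices are square, because $F_m$ has rank $|\mathcal B_m|$ in both theories.

We claim that $G$ is invertible over $\Omega$. To see this, work with stable pairs and set all $s_i$ and $c_r$ to zero. The state $e_{j,\lambda}$ has components only for $m\ge j$, so $\mathcal E$ is block triangular. By Lemma~\ref{lowest}, the lowest coefficients in $y$ of the components with $m=j$ form a basis of $H^*(\Hilb^j\pp^2)$. So the diagonal blocks are invertible over $\cc((y))$.

The same reasoning applies to $\mathcal F$. The component $m=d$ of $f_{d,\nu}$ is a fibre class invariant of $Y^-/E_0$, with insertions on $E_\infty$. Hence $\det G$ is nonzero modulo the $s_i$ and the $c_r$.

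By (\ref{homog}), $\det G$ is homogeneous. Its reduction modulo the $s_i$ is therefore a homogeneous element of $A\otimes K$ with nonzero constant term, so it lies in $K^\times$. As the $s_i$ are nilpotent, $\det G$ is a unit of $\Omega$. This proves the claim.

\emph{Step 3. Coefficients.}
The factorization $G=\mathcal F\mathcal E$ holds in Gromov--Witten theory as well, so $\mathcal E$ is invertible there too. In each theory, then, the $e_{j,\lambda}$ with $j\le M$ form a basis of $F_{\le M}$. The coordinate vector of $v$ in this basis is
$$G^{-1}\big(f_{d,\nu}(v)\big)_{d,\nu}.$$
By Step 1 it has entries in $\Omega$, and it is the same in both theories. By (\ref{homog}) its entries have the stated degrees.

The coordinates do not change when $M$ grows, since $e_{j,\lambda}$ vanishes in $F_{\le M}$ for $j>M$. The degrees occurring in $\Omega$ are bounded below, so only finitely many coordinates are nonzero. For the last assertion, compare the components with $m=0$. That of $e_{0,1}$ is $1$, and that of $v^+(\alpha)$ is $0$.
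\end{proof}

\subsection{Descendents form a basis too}

\begin{prop}\label{inverse}
Every state $v^-_j(\lambda)$ is a finite $\Omega$-linear combination of states $v^+(\alpha)$, with the same coefficients in both theories.
\end{prop}
\begin{proof}
Let $\mathcal M$ be the free $\Omega$-module on the monomials $\alpha$, and $\mathcal N$ the free $\Omega$-module on the symbols $e_{j,\lambda}$. Grade both by weight. The coefficients of Proposition~\ref{key} define a graded map $C:\mathcal M\to\mathcal N$. By that proposition, it suffices to show that $C$ is an isomorphism.

The $s_i$ are nilpotent. So by the graded Nakayama lemma, it suffices to prove that $C$ is bijective after setting all $s_i$ and $c_r$ to zero. The generators of $\mathcal N$ are counted by (\ref{goe}) at $z=t^2$:
$$\prod_{m\ge1}\prod_{a=0}^2\frac1{1-t^{3m-1+a}}=\prod_{k\ge0}\frac1{1-t^{k+2}}.$$
The right side counts the generators of $\mathcal M$. It therefore suffices to prove injectivity in each weight.

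Suppose that $\sum_\alpha b_\alpha\,\alpha$ lies in the kernel, where the $b_\alpha\in K$ are not all zero and the $\alpha$ have a common weight. After multiplying by a power of $y$, we may assume that the $b_\alpha$ are regular at $y=0$ and do not all vanish there. The non-equivariant stable pairs state $\sum b_\alpha v^+(\alpha)$, with $U=1$, is zero.

Apply Lemma~\ref{glue} to a point of $\pp^1\times\pp^2$, in the class $d[\pp^1]$. Take for $\nu$ any monomial in descendents of the classes $h^a$ on a section not containing the point. We obtain
$$\sum_\alpha b_\alpha\,\Z_\PT(\pp^1\times\pp^2|\alpha\nu)_{d[\pp^1]}=0 .$$
Take the lowest coefficient in $y$. By Lemma~\ref{lowest}, the class $\sum b_\alpha(0)\,\alpha$, with $g_{k,2}$ substituted for $\tau_k(o)$, pairs to zero with every monomial in the $g_{k,a}$ on $\Hilb^d\pp^2$. These monomials span the cohomology, so the class vanishes. For large $d$ this contradicts Lemma~\ref{stable}.
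\end{proof}

\section{Descendents and blow-ups}

\subsection{Blow-up formulas}

Let $S=\prod_{i=1}^n\tau_{k_i}(\gamma_i)$. For $J\subset\{1,\dots,n\}$, put $\gamma_J=\prod_{i\in J}\gamma_i$, and let $S^J$ be $S$ with the factors indexed by $J$ removed. Signs are Koszul signs.

\begin{prop}\label{blow}
Let $X\to B$ be a family with a section $\sigma$, and let $\tilde X=\Bl_\sigma X$. Elements of $A$ are evaluated on $\sigma^*T_{X/B}$.

\noindent{\rm(a)} There are $c_J^{j,\lambda}\in A\otimes K$, depending only on $k,k_1,\dots,k_n$ and the indices shown, such that in both theories
$$\Z(X|\tau_k(\sigma)S)_\beta=\sum_J\ \sum_{j\ge1}\ \sum_{\lambda\in\mathcal B_j}\pm\,c_J^{j,\lambda}\,\sigma^*\gamma_J\;\Z(\tilde X|\lambda S^J)_{\beta-j\ell}.$$
A term can be nonzero only if
\begin{equation}\label{bound}
2j+\deg\lambda\le k+2+\sum_{i\in J}(k_i-1).
\end{equation}

\noindent{\rm(b)} Let $j\in\zz$, and let $\lambda$ be any monomial in the $\tau_k(\varepsilon_a)$. There are finitely many $b_J^\alpha\in A\otimes K$, independent of the family, the $\gamma_i$ and $\beta$, such that in both theories
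$$\Z(\tilde X|\lambda S)_{\beta-j\ell}=\sum_J\sum_\alpha\pm\,b_J^\alpha\,\sigma^*\gamma_J\;\Z(X|\alpha S^J)_\beta .$$
\end{prop}
\begin{proof}
For (a), expand $v^+(\tau_k(o))$ by Proposition~\ref{key}, and write
$$c^{j,\lambda}=\sum_Jc_J^{j,\lambda}\prod_{i\in J}s_i.$$
Apply the form $f$ of Lemma~\ref{glue}, with $\nu=1$, and extract the coefficient of $x_1\cdots x_n$. This gives the formula. The degree of $c_J^{j,\lambda}\in A\otimes K$ is the right side of (\ref{bound}) minus the left side, and it cannot be negative.

For (b), do the same with Proposition~\ref{inverse}.
\end{proof}

\subsection{Induction}

\begin{thm}\label{main}
Let $X\to B$ be a family and $S$ an insertion. There are classes $\Theta_{N,\mathbf m}\in H^*(X_N)\otimes K$, indexed by $N\ge0$ and $\mathbf m\in\zz_{>0}^N$, with the following properties. Only finitely many of them are nonzero. For every $\beta$, and in both theories,
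$$\Z(X|S)_\beta=\sum_{N,\mathbf m}p_{N*}\Big(\Theta_{N,\mathbf m}\cdot\Z(X_{N+1}/X_N)_{\beta-m_1\ell_1-\dots-m_N\ell_N}\Big).$$
\end{thm}
\begin{proof}
We argue for all families at once. The induction is on the order of $S$, and for fixed order on the number of its factors. For $S=1$, take $N=0$.

Otherwise write $S=\tau_k(\gamma)S'$, where $k$ is the largest index occurring in $S$ and $S'=\prod_{i=1}^n\tau_{k_i}(\gamma_i)$. Apply Lemma~\ref{move}. Then apply Proposition~\ref{blow}(a) to the diagonal section of $X\times_BX\to X$, whose blow-up is the family $X_2\to X_1$. We obtain
\begin{equation}\label{step}
\Z(X|S)_\beta=\sum_{J,j,\lambda}\pm\,\pi_*\Big(c_J^{j,\lambda}(T_{X/B})\,\gamma\,\gamma_J\cdot\Z\big(X_2/X_1\,\big|\,\lambda S'^J\big)_{\beta-j\ell}\Big).
\end{equation}
The sum is finite, and its coefficients depend neither on $\beta$ nor on the theory. We check that each insertion $\lambda S'^J$ precedes $S$ in the induction.

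\emph{Case $k\ge1$ and $j=1$.} The elements of $\mathcal B_1$ are primary, so $\|\lambda S'^J\|\le\|S\|-k$.

\emph{Case $k\ge1$ and $j\ge2$.} We have $\|\lambda\|\le\deg\lambda$, and (\ref{bound}) gives $\deg\lambda\le k-2+\sum_{i\in J}k_i$. Hence $\|\lambda S'^J\|\le\|S\|-2$.

\emph{Case $k=0$.} All the $k_i$ vanish, and (\ref{bound}) forces $j=1$, $\lambda=1$ and $J=\varnothing$. So the new insertion is $S'$, which has one factor fewer than $S$.

The Kleiman families of $X_2\to X_1$ are the $X_{N+1}\to X_N$ with $N\ge1$. Substituting the induction hypothesis into (\ref{step}) and using the projection formula completes the proof.
\end{proof}

\begin{rmk}
The recursion (\ref{step}) is effective. Its coefficients are found by inverting finite matrices of the toric invariants (\ref{test}). These can be taken from the stable pairs side, so the matrix $\widetilde{\mathsf K}$ is not needed to write down the $\Theta_{N,\mathbf m}$.
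\end{rmk}

Let $H_c^*(\mathcal Z/\mathrm{Cpx}_3)$ be Pardon's algebra of $1$-cycles. On its part of Chern number $d$, multiply the stable pairs homomorphism by $y^{-d}$ and the Gromov--Witten homomorphism by $(-iu)^d$. Extend both $K$-linearly.

\begin{cor}
Let $X$ be a smooth projective threefold, $S$ an insertion and $\beta$ a curve class. There is a class in $H_c^*(\mathcal Z/\mathrm{Cpx}_3)\otimes K$ on which these two homomorphisms take the values $\Z_\PT(X|S)_\beta$ and $\Z_\GW(X|S)_\beta$.
\end{cor}
\begin{proof}
The space of cycles of class $\beta-\sum m_i\ell_i$ in the family $X_{N+1}\to X_N$ is compact, and $X_N$ is smooth. So the pullback of $\Theta_{N,\mathbf m}$ to this space defines a class in Pardon's algebra. Add these classes.
\end{proof}

\subsection{Consequences I}

\begin{thm}\label{equiv}
For a family $X\to B$ the following are equivalent.
\begin{enumerate}
\item[\rm(i)] The correspondence holds for all insertions and all curve classes, on $X\to B$ and on all its base changes.
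\item[\rm(ii)] The correspondence holds without insertions, in all curve classes, on every family $X_{N+1}\to X_N$.
\end{enumerate}
If $B$ is a point, then {\rm(i)} is the Pandharipande--Pixton conjecture for $X$.
\end{thm}
\begin{proof}
Assume (ii). The Kleiman families of a base change of $X$ are base changes of those of $X$, so they satisfy (ii) as well. Theorem~\ref{main} now gives (i).

Assume (i). We show that $X_2\to X_1$ also satisfies (i); then (ii) follows by induction on $N$. A base change of $X_2\to X_1$ has the form $\tilde X'=\Bl_\sigma X'$, where $X'\to B'$ is a base change of $X$ with a section $\sigma$. We have
$$H^*(\tilde X')=H^*(X')\oplus H^*(B')\,\varepsilon_0\oplus H^*(B')\,\varepsilon_1 .$$
By multilinearity it suffices to treat the insertions $\lambda S$ of Proposition~\ref{blow}(b). That proposition expresses their invariants through invariants of $X'$, with the same coefficients in both theories.

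If $B$ is a point, every base change is a product $X\times B'$. By the K\"unneth formula and multilinearity, its invariants are determined by those of $X$.
\end{proof}

\begin{cor}\label{conj}
The following statements are equivalent.
\begin{enumerate}
\item[\rm(1)] The correspondence holds for all families, without insertions.
\item[\rm(2)] The correspondence holds for all families and all primary insertions.
\item[\rm(3)] The correspondence holds for all families and all descendent insertions.
\end{enumerate}
They follow from Pardon's conjecture for families \cite[\S1.4]{pardon}. They imply the descendent correspondence for every smooth projective threefold, also equivariantly for any torus action. They also imply Conjectures I and II of \cite{pand} over smooth bases.
\end{cor}
\begin{proof}
Clearly (3) implies (2), and (2) implies (1). By Theorem~\ref{equiv}, (1) implies (3).

Pardon conjectures the correspondence for every compactly supported class on the relative cycle space. Apply this to the pullbacks of classes in $H^*_c(B)$ to the cycles of class $\beta$. By Poincar\'e duality on $B$ we obtain (1).

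The equivariant statement is (3) for the Borel construction over products of projective spaces. Conjecture I of \cite{pand} is (3).

Conjecture II concerns insertions in which several descendents are tied to one point. Take the base change of $X$ to a fibre power of $X$, with one factor for each such point. Insert the descendents at the tautological sections. Then multiply by the given cohomology classes and push forward to $B$, as in Lemma~\ref{move}. The powers of $c_3(T_{X/B})$ in the rule of \cite{pand} are the excess classes arising from the products of diagonals in (\ref{bar}).
\end{proof}

The stable pairs half of Theorem~\ref{main} gives a statement of its own.

\begin{cor}
Suppose the stable pairs series without insertions of the families $X_{N+1}\to X_N$ are rational. Then all descendent stable pairs series of $X$ are rational.
\end{cor}

\subsection{Consequences II}\label{uncond}

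Theorem~\ref{equiv} can be used in both directions. We first apply it to known descendent correspondences.

\begin{cor}
Let $X$ be a smooth projective toric threefold, or a smooth Fano complete intersection threefold in projective space. Then the correspondence holds for all insertions on all the families $X_{N+1}\to X_N$.
\end{cor}
\begin{proof}
Condition (i) holds by Theorem~\ref{toric} in the first case, and by \cite{ob} in the second. The proof of Theorem~\ref{equiv} shows that (i) passes to all the Kleiman families.
\end{proof}

For $N\ge3$ these families lie outside the scope of Pardon's theorem. Indeed, a line in the first exceptional plane through the next two centres has Chern number $-2$.

In the other direction, Pardon's theorem gives the primary correspondence for every family whose fibres have nef anticanonical class. This suffices when one blow-up is enough.

\begin{cor}
Let $X\to B$ be a family such that the blow-up of any fibre at any point has nef anticanonical class. Then the correspondence holds for $\tau_k(\gamma)S$ whenever $k\le2$, the class $\gamma$ is arbitrary, and $S$ is primary.

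This applies to all families whose fibres have $-K=2H$ with $H$ very ample, for instance to families of cubic threefolds.
\end{cor}
\begin{proof}
By (\ref{bound}), either $j=1$, or $j=2$ and $\lambda=1$. So all the insertions on the right of (\ref{step}) are primary, and Pardon's theorem applies to $X_2\to X_1$. In the examples, the anticanonical class of a blow-up is $2(H-E)$, which is nef.
\end{proof}

\subsection{An example}

We compute the first two cases of Proposition~\ref{blow}(a), with $S=1$. For $k\le1$, the bound (\ref{bound}) leaves only $j=1$. The coefficients are therefore determined by the test forms with $d=1$, which count lines through $o$.

These lines are parametrized by $\pp(V)$. At $o$, the tangent space of the line has Chern class $t=-h$, and its normal space has first Chern class $n=c_1+h$. In the localization formula for stable pairs on the line \cite{pt}, the pairs with $r$ points at $o$ contribute $\binom{n/t}{r}q^r$. On such a pair we have
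$$\tau_1(o)=(rt-n/2)\,\tau_0(o).$$
Summing over $r$ replaces $rt$ by $nq/(1+q)$. A line whose normal bundle has degree $e$ contributes $q(1+q)^e$ in total.

Let $\nu$ be the element of $\mathcal B_1$ corresponding to $h^a$, placed on $E_\infty$. Let $\lambda\in\mathcal B_1$ correspond to $h^b$. Including the normalizing powers of $y$, we find
\begin{align*}
\Z(Y^+|\tau_0(o)\,\nu)_1&=\frac{(1+q)^2}{q}\int_{\pp(V)}h^a,\\
\Z(Y^+|\tau_1(o)\,\nu)_1&=\frac{q^2-1}{2q}\int_{\pp(V)}(c_1+h)\,h^a,\\
\Z(Y^-|\lambda\,\nu)_{(1,1)}&=-\int_{\pp(V)}h^{a+b}.
\end{align*}
Formula (\ref{step}) now gives, for every family, every class $\gamma$ and both theories,
\begin{align*}
\Z(X|\tau_0(\gamma))_\beta&=-\frac{(1+q)^2}{q}\;\pi_*\Big(\gamma\cdot\Z(X_2/X_1)_{\beta-\ell}\Big),\\
\Z(X|\tau_1(\gamma))_\beta&=\frac{1-q^2}{2q}\;\pi_*\Big(\gamma\cdot\Z(X_2/X_1|\tau_0(\varepsilon_1))_{\beta-\ell}\\
&\hspace{7em}+\gamma\,c_1(T_{X/B})\cdot\Z(X_2/X_1)_{\beta-\ell}\Big).
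\end{align*}
The first line is a families version of the familiar formula that replaces a point condition by a blow-up; compare \cite{ke}. One more application of (\ref{step}) removes the remaining primary insertion from the second line.

\begin{thebibliography}{99}

\bibitem{behrend} K. Behrend, \emph{The Pardon algebra for zero-cycles}, arXiv:2604.05534.

\bibitem{es} G. Ellingsrud and S. A. Str{\o}mme, \emph{Towards the Chow ring of the Hilbert scheme of $\pp^2$}, J. Reine Angew. Math. 441 (1993).

\bibitem{gath} A. Gathmann, \emph{Gromov--Witten invariants of blow-ups}, J. Algebraic Geom. 10 (2001).

\bibitem{goe} L. G\"ottsche, \emph{The Betti numbers of the Hilbert scheme of points on a smooth projective surface}, Math. Ann. 286 (1990).

\bibitem{hlr} J. Hu, T.-J. Li and Y. Ruan, \emph{Birational cobordism invariance of uniruled symplectic manifolds}, Invent. Math. 172 (2008).

\bibitem{ke} H.-Z. Ke, \emph{Stable pair invariants under blow-ups}, arXiv:1407.6138.

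\bibitem{kleiman} S. Kleiman, \emph{Multiple-point formulas I: iteration}, Acta Math. 147 (1981).

\bibitem{li} J. Li, \emph{A degeneration formula of GW-invariants}, J. Differential Geom. 60 (2002).

\bibitem{liwu} J. Li and B. Wu, \emph{Good degeneration of Quot-schemes and coherent systems}, Comm. Anal. Geom. 23 (2015).

\bibitem{mnop} D. Maulik, N. Nekrasov, A. Okounkov and R. Pandharipande, \emph{Gromov--Witten theory and Donaldson--Thomas theory, I and II}, Compos. Math. 142 (2006).

\bibitem{mp} D. Maulik and R. Pandharipande, \emph{A topological view of Gromov--Witten theory}, Topology 45 (2006).

\bibitem{mpt} D. Maulik, R. Pandharipande and R. Thomas, \emph{Curves on K3 surfaces and modular forms}, J. Topol. 3 (2010).

\bibitem{mr} D. Maulik and D. Ranganathan, \emph{The GW/PT conjectures for toric pairs}, arXiv:2603.07772.

\bibitem{ob} G. Oberdieck, \emph{Marked relative invariants and GW/PT correspondences}, arXiv:2112.11949.

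\bibitem{pand} R. Pandharipande, \emph{Moduli of curves and moduli of sheaves}, arXiv:2501.15607.

\bibitem{pp0} R. Pandharipande and A. Pixton, \emph{Descendent theory for stable pairs on toric 3-folds}, arXiv:1011.4054.

\bibitem{pp1} R. Pandharipande and A. Pixton, \emph{Gromov--Witten/Pairs descendent correspondence for toric 3-folds}, Geom. Topol. 18 (2014), arXiv:1203.0468.

\bibitem{pp2} R. Pandharipande and A. Pixton, \emph{Gromov--Witten/Pairs correspondence for the quintic 3-fold}, J. Amer. Math. Soc. 30 (2017), arXiv:1206.5490.

\bibitem{pt} R. Pandharipande and R. Thomas, \emph{The 3-fold vertex via stable pairs}, Geom. Topol. 13 (2009).

\bibitem{pardon} J. Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\end{thebibliography}

\end{document}
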